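\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\toll}{\mathrm{toll}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Spend}{\textsc{Spend}}
\newcommand{\Toll}{\textsc{TicketToll}}

\title{An Exponentially Better Competitive Ratio for\\ Online Multi-Level Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study network design in the online-time model on trees, a problem known as multi-level aggregation. Requests arrive over time at the nodes of a weighted tree and accumulate waiting cost until a rooted subtree containing them is bought. We give a deterministic algorithm with competitive ratio $O(\log^2 D)$ on trees of depth $D$ and $O((\log\log n)^2)$ on trees with $n$ leaves, for arbitrary waiting costs. To our knowledge, the best previous ratios were linear in $\min\{D,\log n\}$, even for hard deadlines. The algorithm lets an edge fund the early service of other requests only after a payment for that edge has come due, and it pools these funds in a binary hierarchy of levels. We also derive a learning-augmented algorithm that is optimal for correct predictions and keeps the new worst-case guarantee. We do not settle whether a constant ratio is possible.
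\end{abstract}

\section{Introduction}

Online graph problems come in two information models. In the \emph{online-list} model, a request must be served before the next one is shown. In the \emph{online-time} model, requests arrive over time and may be left waiting. Bernardini et al.~\cite{BLMMSS22} study input predictions for network design in the first model and for routing in the second. They close by proposing the study of further online-time problems.

We take up the combination that they leave out, network design in the online-time model. The first obstacle here has nothing to do with predictions. No learning-augmented algorithm has a better worst case than the best online algorithm. For online TSP and online Steiner tree this benchmark is known~\cite{AFLST01,IW91}. For network design over time it is a well-known open problem even when the network is a tree~\cite{BBB20}.

\textbf{Multi-level aggregation. }
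In the \emph{Multi-Level Aggregation Problem} (MLAP) we are given a tree with root $r$ and positive edge weights. A request $q$ is released at a time $a_q$ at a node $v_q\neq r$. It comes with a waiting-cost function $\delta_q\colon[a_q,\infty)\to[0,\infty]$ that is nondecreasing, left-continuous, zero at $a_q$, and tends to infinity. At any time the algorithm may perform a \emph{service}: it pays the weight of a subtree containing $r$, and this serves all pending requests in the subtree. The subtree cannot be reused later. A request served at time $t$ costs $\delta_q(t)$ in addition. The goal is to minimize the total cost. Thus MLAP is the online-time version of the Steiner tree problem on a tree. Up to a factor of two, it is also the problem of serving the requests by instantaneous round trips from a depot.

\textbf{Deadlines. }
In the most studied special case, $\delta_q$ is zero up to a deadline $d_q$ and infinite afterwards.

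An algorithm is \emph{$\rho$-competitive} if its cost is at most $\rho\cdot\OPT$ on every input, where $\OPT$ is the optimal offline cost. Let $D$ be the depth of the tree and $n$ its number of leaves. Constant ratios are known for a single edge~\cite{DGS01}, for depth two~\cite{BKLMS13} and for paths~\cite{BBCJSS13}. For general trees, Bienkowski et al.~\cite{BBB20} proved $O(D^42^D)$ and asked whether a constant is possible. For deadlines, this was improved to $O(D)$ by Buchbinder et al.~\cite{BFNT17} and to $D$ by McMahan~\cite{McM21}. For general waiting costs, Azar and Touitou obtained $O(D^2)$~\cite{AT19} and a ratio logarithmic in the size of the tree~\cite{AT20}. The best lower bound we know of is $4$~\cite{BBB21}. To our knowledge, every previous guarantee that depends only on the tree grows at least linearly in
\[
H=\min\{D,\ 1+\lfloor\log_2 n\rfloor\}.
\]

\subsection{Our contributions}

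\paragraph{A ratio polylogarithmic in the depth.}
Our main result improves the dependence on $H$ exponentially.

\begin{theorem}\label{thm:main}
MLAP with arbitrary waiting costs admits a deterministic online algorithm with competitive ratio $O(\log^2(H+1))$. In particular, the ratio is $O(\log^2 D)$ and $O((\log\log n)^2)$.
\end{theorem}

We prove it for a variant with \emph{penalties}. A request $q$ now has a window $[a_q,d_q]$ and a penalty $\pi_q\in(0,\infty]$, which is paid if no service in the window contains $v_q$. Hard deadlines correspond to $\pi_q=\infty$. Theorem~\ref{thm:main} follows from the next result by two short reductions.

\begin{theorem}\label{thm:core}
Let $k\ge2$ be an integer. On trees of depth at most $2^{k-1}$, MLAP with penalties admits a deterministic $108k(k+2)$-competitive algorithm. For hard deadlines its ratio is at most $36k(k+2)$.
\end{theorem}

The algorithms of~\cite{BFNT17,AT19,McM21} share a principle: whenever an edge is bought, a budget proportional to its weight is spent on the most urgent requests below it. The edges bought in this way receive budgets too, and this cascade costs a factor of $D$. We change the principle in two ways.

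First, an edge earns a budget only after the deadline for which it was paid has passed. Payments that are outstanding at the same time count for at most one copy of the edge. We track this with \emph{tickets}. There is no cascade, so each ticket can afford a much larger budget.

Second, budgets from different ancestors might now be wasted on rebuying the same edges, which earns no further tickets. We therefore collect money at \emph{gates} until it is $k$ times the amount that could be wasted in a band of levels below the gate. The bands are arranged so that money passes at most $k$ gates and each edge lies in at most $k$ bands.

\paragraph{Input predictions.}
For hard deadlines, let $\hat R$ be a prediction of the request set $R$, of any size. Let
\[
\eta=\OPT(R\setminus\hat R)+\OPT(\hat R\setminus R).
\]
This is a coarse instance of the cover error of~\cite{BLMMSS22}: hyperedges have unbounded size and cost the optimum of the erroneous requests they cover.

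\begin{theorem}\label{thm:pred}
MLAP with hard deadlines admits a learning-augmented algorithm with cost at most
\[
\min\bigl\{\OPT+O(\log^2(H+1))\cdot\eta,\ \ O(\log^2(H+1))\cdot\OPT\bigr\}.
\]
\end{theorem}

\subsection{Further related work}

Several of our ingredients have precedents. Spending on the earliest deadlines and recording partial payments in counters come from~\cite{BBB20,BFNT17,AGGP17,AT19}. Treating waiting costs as penalties is close to~\cite{AT20}. A single gate resembles the doubling algorithm for the single-phase problem in~\cite{BBB21}. Our bands are the intervals of a Fenwick tree~\cite{Fen94}, and the depth reduction uses heavy paths~\cite{ST83} with standard rounding. We also recall a 2025 preprint of Turkoglu and Sun on the deadline case. It uses path decompositions and losses of $1+1/D$ per level, and obtains ratios linear in the depth and in the caterpillar dimension. We have not seen the tickets or the hierarchy of gates elsewhere.

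Offline, the deadline case has a $2$-approximation~\cite{BMV09}. Other logarithmic bounds for online graph problems were settled recently, for graph exploration~\cite{BCZ26} and for the greedy Steiner forest algorithm~\cite{GHHJ26}. Our proofs do not use any of these results.

\subsection{Organization}

Section~\ref{sec:tools} introduces bands and tickets. Section~\ref{sec:alg} gives the algorithm and proves Theorems~\ref{thm:core} and~\ref{thm:main}. Section~\ref{sec:pred} treats predictions. The appendix contains the two reductions and the termination argument.

\section{Bands and tickets}\label{sec:tools}

We consider MLAP with penalties on a tree of depth at most $2^{k-1}$, with finitely many requests. For a node $f\ne r$, let $w(f)$ be the weight of the edge to its parent. A service is then a set of nodes that contains $r$ and is closed under taking parents. We write $T_v$ for the subtree rooted at $v$, and say that $q$ is in $T_v$ if $v_q$ is. At each time $t$, requests are released first and the service, if any, comes next.

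\paragraph{Bands.}
Let $v$ have depth $j$, where the root has depth $0$. Its \emph{rank} $\rk(v)$ is the largest $i\le k-1$ such that $2^i$ divides $j$. Its \emph{band} $B(v)$ consists of the nodes of $T_v$ with depth in $(j,\,j+2^{\rk(v)}]$.

\begin{observation}\label{obs:bands}
Every node lies in at most $k$ bands. If $v$ has depth $j$ and $u\in B(v)$ is a non-leaf of depth $j+2^{\rk(v)}$, then $\rk(u)>\rk(v)$.
\end{observation}

\begin{proof}
Distinct depths of the same rank have disjoint depth intervals, so a node lies in at most one band per rank. A non-leaf has depth below $2^{k-1}$. In the second claim we therefore have $\rk(v)<k-1$, and $j$ is an odd multiple of $2^{\rk(v)}$.
\end{proof}

\paragraph{Tickets.}
Each node $f\neq r$ holds \emph{tickets} of total amount at most $w(f)$. A ticket has an amount and a date, and its date is never earlier than the time at which it is issued. If a new ticket raises the total above $w(f)$, the excess is discarded from the latest dates, splitting a ticket if necessary. Let $L_f(d)$ be the amount held with date at most $d$. Issuing a ticket of amount $z$ and date $d'$ leaves $L_f(d)$ unchanged for $d<d'$, and
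\begin{equation}\label{eq:issue}
L_f(d)\leftarrow\min\{w(f),\,L_f(d)+z\}\qquad\text{for } d\ge d'.
\end{equation}
At the end of time $t$, after any service, the tickets dated $t$ are \emph{redeemed} and removed. For a time interval $G$, let $A(f,G)$ be the amount redeemed at $f$ during $G$. For a node set $B$, let $A(B,G)=\sum_{f\in B}A(f,G)$. We drop $G$ when it is the whole time line, and write $A$ for the total over all nodes.

\begin{lemma}\label{lem:tickets}
At any moment in a time interval $G$, let $Z_f(d)$ be $L_f(d)$ plus the amount redeemed at $f$ since the beginning of $G$. Then $Z_f(d)$ is nondecreasing both in $d$ and over time. Moreover, $Z_f(d)\le A(f,G)$ for every $d\in G$.
\end{lemma}

\begin{proof}
By~\eqref{eq:issue}, issuing a ticket never decreases $L_f(d)$. A redemption adds to the second term at least what it removes from the first. From the end of time $d$ on we have $L_f(d)=0$, and throughout $G$ the second term is at most $A(f,G)$.
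\end{proof}

\section{Online aggregation with penalties}\label{sec:alg}

\subsection{The algorithm}

Let $\gamma=6k(k+2)$. The algorithm \Toll{} pays for everything with fictitious money. Besides the tickets, it maintains the following quantities.
\begin{itemize}
\item Each request has a \emph{residual penalty} $\res(q)$, initially $\pi_q$. A request is \emph{active} if it is released, unserved, and has $\res(q)>0$.
\item Each node $f\ne r$ has a \emph{counter} $c_f$, the money paid towards its next purchase. It also has a \emph{credit}, which grows by $\gamma z$ whenever an amount $z$ of its tickets is redeemed.
\item Each node $v$ has a \emph{gate} with a \emph{purse}. Money in a purse carries a date, and $b_v(d)$ is the amount with date at most $d$.
\end{itemize}
Counters, credits and purses start at zero. A service is performed at time $t$ exactly if some active request has deadline $t$.

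\begin{algo}[Service at time $t$]\leavevmode
\begin{enumerate}[(i)]
\item Set $S=\{r\}$. For every node $v$ set $x_v=0$ and define
\[
\toll_v(d)=k\sum_{f\in B(v)}L_f(d).
\]
This function uses the tickets held now and stays fixed during the service.
\item Run $\Spend(r,\infty)$, and stop it as soon as no active request has deadline $t$. This is the \emph{forced call}.
\item Perform the service $S$. For every $v$, let $h$ be the earliest deadline of an active request in $T_v$, or $\infty$ if there is none. Raise every date in the purse of $v$ that is below $h$ to $h$.
\end{enumerate}
\end{algo}

The variable $x_v$ records how much has been paid out of the purse of $v$ in the current service. The gate of $v$ is \emph{open} for $d$ if $b_v(d)=0$ and $x_v\ge\toll_v(d)$. A request counts as served from the moment its node joins $S$.

\begin{algo}[$\Spend(v,y)$, a call at a node $v\in S$ with money $y$]\leavevmode

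\noindent Repeat the following while $y>0$ and $T_v$ contains an active request. Money left at the end is discarded.

Let $q$ be an active request in $T_v$ with the earliest deadline, and let $d=d_q$. Let $f$ be the highest node outside $S$ on the path to $v_q$. The \emph{route} is the sequence $v=v_0,v_1,\dots$ in which $v_{i+1}$ is the deepest ancestor of $f$ in $B(v_i)$. It ends at the first node whose band contains $f$. Test the gates on the route in order until one is not open for $d$. A payout call, defined in~(iii), skips the gate of $v_0$.
\begin{enumerate}[(i)]
\item \emph{Investment.} Suppose all tested gates are open. Let $z=\min\{y,\ \res(q),\ w(f)-c_f\}$. Move $z$ from $y$ to $c_f$, lower $\res(q)$ by $z$, and issue a ticket of amount $z$ and date $d$ at $f$.

If now $c_f=w(f)$, then \emph{buy} $f$: set $c_f=0$ and add $f$ to $S$. Then withdraw the entire credit $y'$ of $f$ and run the \emph{credit call} $\Spend(f,y')$.
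\item \emph{Deposit.} Otherwise let $u$ be the gate that is not open. Suppose $x_u+b_u(d)<\toll_u(d)$. Let $z=\min\{y,\ k\cdot\res(q),\ \toll_u(d)-x_u-b_u(d)\}$. Move $z$ from $y$ to the purse of $u$ with date $d$, and lower $\res(q)$ by $z/k$.
\item \emph{Payout.} In the remaining case, $y'=b_u(d)$ is positive. Remove this money from the purse, add $y'$ to $x_u$, and run the \emph{payout call} $\Spend(u,y')$.
\end{enumerate}
\end{algo}

Investments and deposits are called \emph{payments for $q$}, and $d_q$ is their deadline. By Observation~\ref{obs:bands}, ranks increase strictly along a route. Appendix~\ref{app:term} shows that each service ends after polynomially many steps. Hence every request becomes inactive by its deadline, and requests with $\pi_q=\infty$ are served.

Let $M$ be the total amount of the payments made by forced calls and credit calls. Payout calls only pass on money from these two sources.

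\begin{lemma}\label{lem:cost}
The cost of \Toll{} is at most $3M$. For hard deadlines it is at most $M$.
\end{lemma}

\begin{proof}
Money is invested at most once, so the investments total at most $M$. They cover the cost of all services. Money that leaves a purse can only enter purses of higher rank, so the deposits total at most $kM$. A penalty is incurred only for a request whose residual has dropped to zero. Hence the penalties total at most $M+kM/k$.
\end{proof}

\subsection{Analysis}

Fix an optimal solution with at most one service at each time. Let $W^*$ be its service cost and $\Pi^*$ its total penalty. A \emph{visit} of $v$ is a time at which an optimal service contains $v$. The visits of $v$ cut the time line into \emph{periods}: a first period before any visit, and one half-open interval $[o,o')$ for each visit $o$, where $o'$ is the next visit or $\infty$.

Consider a payment made at time $t$ for a request $q$ in $T_v$. We call it
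\begin{itemize}
\item \emph{penalized} if the optimal solution pays $\pi_q$;
\item \emph{urgent at $v$} if $t$ and $d_q$ lie in the same period of $v$;
\item \emph{certified at $v$} if it is urgent at $v$ and not penalized.
\end{itemize}
Every visit of a descendant of $v$ is a visit of $v$. So a payment that is urgent at $v$ is urgent at every node on the path from $v$ to $v_q$. Since payments lower residuals,
\begin{equation}\label{eq:pen}
\text{penalized investments total at most }\Pi^*,\qquad
\text{penalized payments total at most }k\Pi^*.
\end{equation}

\begin{observation}\label{obs:old}
Let $p$ be a payment for $q$ that is certified at $v$ and made in the period $G$ of $v$. Then $G$ is not the first period, and $q$ is active from the beginning of $G$ until $p$. During this time:
\begin{enumerate}[(a)]
\item every payment made by a call at $v$ or at an ancestor of $v$ has deadline at most $d_q$, so it is urgent at $v$ if its request is in $T_v$;
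\item no credit call or payout call at $v$ ends with money left.
\end{enumerate}
\end{observation}

\begin{proof}
The optimal solution serves $q$ at a visit of $v$ no later than $d_q\in G$. This visit is at or before the beginning of $G$, so $q$ is released by then. An inactive request never becomes active again. Both consequences now follow from the definition of \Spend.
\end{proof}

Let $X$ be the total amount of those payments of forced calls and credit calls that are urgent at the node of the call. A forced call pays only for requests due at the current time, so all its payments count in $X$. Credit calls spend at most $\gamma A$. Hence
\begin{equation}\label{eq:money}
M\le X+\gamma A .
\end{equation}
We bound $A$ in terms of $X$ in Lemma~\ref{lem:A}, and $X$ in terms of $A$ in Lemma~\ref{lem:X}.

\begin{lemma}\label{lem:A}
$A\le 2W^*+\Pi^*+X/\gamma$.
\end{lemma}

\begin{proof}
Fix a node $f\neq r$ and a period $G$ of $f$. Let $P$ be the amount of penalized investments in $f$ during $G$. Let $U$ be the amount paid during $G$ by credit calls at $f$ in payments that are urgent at $f$. We show that
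\begin{equation}\label{eq:Af}
A(f,G)\le 2w(f)+P+U/\gamma,
\end{equation}
and that $A(f,G)\le P$ if $G$ is the first period. Summing over all periods and nodes then proves the lemma, by~\eqref{eq:pen}.

A ticket that is both issued and redeemed in $G$ comes from an investment that is urgent at $f$. That investment is penalized or certified at $f$. Suppose first that no investment in $f$ during $G$ is certified at $f$, which is the case in the first period. Then $A(f,G)$ is at most $P$ plus the amount held at the beginning of $G$. This amount is at most $w(f)$, and it is zero in the first period.

Otherwise, let $p$ be the last such certified investment. Let $\mu$ be the last moment in $G$ before $p$ at which $f$ is bought, or the beginning of $G$ if there is none. The tickets redeemed in $G$ fall into four groups.
\begin{itemize}
\item Tickets issued after $p$ are penalized and amount to at most $P$.
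\item Tickets issued after $\mu$, up to and including $p$, amount to at most $w(f)$. Indeed, the counter of $f$ is not reset in between.
\item Tickets held at the moment $\mu$ amount to at most $w(f)$.
\item Tickets redeemed in $G$ before $\mu$ had their credit handed to credit calls in $G$ that start no later than $\mu$. These calls end before $p$, since $f$ receives no investment in a service after it is bought. By Observation~\ref{obs:old}, they spend all their money in payments that are urgent at $f$. So these tickets amount to at most $U/\gamma$.
\end{itemize}
Adding the four bounds gives~\eqref{eq:Af}.
\end{proof}

For the other direction we follow the money through the gates. A payment \emph{reaches} $v$ if it passes the tested gate of $v$ or is deposited there. It \emph{leaves} $v$ if it passes the tested gate of $v$ or is made by a payout call at $v$. A payment that leaves $v$ is either invested in $B(v)$ or reaches the next gate on its route.

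Let $\In(v)$ be the total amount of the payments that reach $v$ and are certified at $v$. Let $\Out(v)$ be the total amount of the payments that leave $v$, reach the next gate, and are urgent at $v$. Put $\theta=k/(k-1)\le2$. The next lemma is the core of the analysis. It says that money entering a gate is passed on almost without loss, except for an amount covered by the tickets in the band.

\begin{lemma}\label{lem:gate}
For every node $v$, we have $\In(v)\le\theta\cdot\Out(v)+(k+2)\,A(B(v))$.
\end{lemma}

\begin{proof}
We prove the inequality within each period $G$ of $v$, writing $\In(v,G)$ and $\Out(v,G)$ for the payments made in $G$. We may assume $\In(v,G)>0$. Let $p^*$ be the last payment counted in $\In(v,G)$, and let $d^*\in G$ be its deadline. We consider only the execution from the beginning of $G$ up to and including $p^*$. Observation~\ref{obs:old} applies throughout.

Call the money of the payments in $\In(v,G)$ \emph{marked}. An \emph{event} occurs when a marked payment passes the open gate of $v$, or when a payout at $v$ contains marked money. The \emph{date} of an event is the deadline for which the gate was tested. Number the services that contain an event by $1,\dots,m$, and define the following.
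\begin{itemize}
\item $d_i$ is the date of the first event in service $i$.
\item $h_i$ is the earliest deadline of an active request in $T_v$ at the end of service $i$. If service $i$ contains $p^*$, we regard it as ending with $p^*$ and put $h_i=d^*$.
\item $Y$ is the total amount of all payments that leave $v$ in these $m$ services.
\end{itemize}
No payment reaches $v$ while a payout call at $v$ is running, because all calls nested in it are at proper descendants of $v$. So each payout call at $v$ that we consider ends before $p^*$. By Observation~\ref{obs:old}(b), it spends all its money.

\emph{Step 1: the marked money.} Marked money that has passed the gate or has been paid out is counted in $Y$. The rest is in the purse just after $p^*$. Its dates are at most $d^*$, because the request of $p^*$ has been active all along. Its amount is therefore at most $b_v(d^*)$.

If $p^*$ passed the gate, then $b_v(d^*)=0$. If $p^*$ was deposited at $v$, then $b_v(d^*)\le\toll_v(d^*)$. By Lemma~\ref{lem:tickets}, $\toll_v(d^*)\le k\,A(B(v),G)$. Hence
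\begin{equation}\label{eq:step1}
\In(v,G)\le Y+k\,A(B(v),G).
\end{equation}

\emph{Step 2: the dates increase.} No request is released during a service. So every deadline for which the gate of $v$ is tested in service $i$ is at most $h_i$, and so is the deadline of every payment that leaves $v$ in that service.

The first event of service $i+1$ involves marked money of date at most $d_{i+1}$. If this money was in the purse at the end of service $i$, its date is at least $h_i$ by step~(iii) of the service. Otherwise it arrived later, in a payment certified at $v$. The request of that payment was active at the end of service $i$, by Observation~\ref{obs:old}. Its deadline, and hence the date of the money, is again at least $h_i$. Thus
\begin{equation}\label{eq:step2}
d_1\le h_1\le d_2\le h_2\le\dots\le d_m\le h_m\le d^*.
\end{equation}

\emph{Step 3: the tolls are spent.} Let $\toll^i_v$ be the toll function of service $i$. At the first event of that service, the gate is open for $d_i$ or a payout for $d_i$ takes place. Either way $x_v\ge\toll^i_v(d_i)$ holds afterwards. The entire amount $x_v$ leaves $v$ in service $i$, so
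\begin{equation}\label{eq:step3}
\sum_{i=1}^m\toll^i_v(d_i)\le Y.
\end{equation}

\emph{Step 4: little is invested in the band.} For $f\in B(v)$, let $I_{f,i}$ be the amount that leaves $v$ in service $i$ and is invested in $f$. It is at most $w(f)$, since $f$ receives no investment in a service after it is bought. All its tickets have date at most $h_i$. Use superscripts $i-$ and $i+$ for the beginning and the end of service $i$. By~\eqref{eq:issue}, and since nothing is redeemed during a service,
\[
I_{f,i}\ \le\ L^{i+}_f(h_i)\ =\ L^{i-}_f(d_i)+\bigl(Z^{i+}_f(h_i)-Z^{i-}_f(d_i)\bigr).
\]
By~\eqref{eq:step2} and Lemma~\ref{lem:tickets}, $Z^{i+}_f(h_i)\le Z^{(i+1)-}_f(d_{i+1})$ and $Z^{m+}_f(h_m)\le A(f,G)$. So the terms in parentheses sum over $i$ to at most $A(f,G)$. Summing over $f\in B(v)$ and using~\eqref{eq:step3} gives
\[
\sum_{f,i}I_{f,i}\ \le\ \frac1k\sum_{i=1}^m\toll^i_v(d_i)+A(B(v),G)\ \le\ \frac Yk+A(B(v),G).
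\]

The rest of $Y$ reaches the next gate, and it is urgent at $v$ by Observation~\ref{obs:old}(a). Therefore $Y\le Y/k+A(B(v),G)+\Out(v,G)$, that is,
\[
Y\le\theta\bigl(A(B(v),G)+\Out(v,G)\bigr).
\]
Substituting this into~\eqref{eq:step1} and using $\theta\le2$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:X}
$X\le\frac\gamma2\,(A+\Pi^*)$.
\end{lemma}

\begin{proof}
Write $\In(v)=E(v)+\In'(v)$. Here $E(v)$ counts the payments of forced calls and credit calls at $v$, and $\In'(v)$ counts the payments that come from the previous gate of their route. A payment in $X$ is penalized or is counted in some $E(v)$. By~\eqref{eq:pen},
\[
X\le\sum_vE(v)+k\Pi^*.
\]
Multiply Lemma~\ref{lem:gate} by $\theta^{\rk(v)}$ and sum over $v$. We have $1\le\theta^{\rk(v)}\le\theta^{k-1}<3$, and every node lies in at most $k$ bands. Hence
\[
\sum_v\theta^{\rk(v)}\bigl(E(v)+\In'(v)\bigr)\le\sum_v\theta^{\rk(v)+1}\Out(v)+3k(k+2)A.
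\]
A payment counted in $\Out(v)$ reaches a gate $u$ with $\rk(u)\ge\rk(v)+1$, and it is urgent at $u$. So it is counted in $\In'(u)$ unless it is penalized. A penalized payment is counted for at most $k$ nodes $v$. By~\eqref{eq:pen},
\[
\sum_v\theta^{\rk(v)+1}\Out(v)\le\sum_u\theta^{\rk(u)}\In'(u)+3k^2\Pi^*.
\]
The terms $\In'$ cancel. We obtain $X\le3k(k+2)A+(3k^2+k)\Pi^*$, and $3k(k+2)=\gamma/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Lemmas~\ref{lem:A} and~\ref{lem:X} give $A\le2W^*+\Pi^*+(A+\Pi^*)/2$. Hence $A\le4W^*+3\Pi^*$. By~\eqref{eq:money},
\[
M\le\frac\gamma2(A+\Pi^*)+\gamma A\le\gamma\,(6W^*+5\Pi^*)\le36k(k+2)\cdot\OPT.
\]
Lemma~\ref{lem:cost} now yields both bounds.
\end{proof}

\subsection{Extensions}

Both of the following reductions are proved in Appendix~\ref{app:red}.

\paragraph{Deep trees.}
The depth can be reduced at a constant loss.

\begin{lemma}\label{lem:depth}
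A $\rho$-competitive algorithm for MLAP with penalties on trees of depth at most $1+\lfloor\log_2n\rfloor$ yields a $4\rho$-competitive algorithm on all trees with $n$ leaves.
\end{lemma}

\paragraph{Arbitrary waiting costs.}
A waiting-cost function can be replaced by several penalties.

\begin{lemma}\label{lem:delay}
On any tree, a $\rho$-competitive algorithm for MLAP with penalties yields a $(2\rho+1)$-competitive algorithm for MLAP with arbitrary waiting costs.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:core} with $k=\max\{2,\,1+\lceil\log_2H\rceil\}$. Use Lemma~\ref{lem:depth} if $H<D$, and then Lemma~\ref{lem:delay}. The ratio is at most $864k(k+2)+1$.
\end{proof}

\section{Online aggregation with predictions}\label{sec:pred}

We now consider hard deadlines. Let $\rho$ be the ratio in Theorem~\ref{thm:main}, and fix an optimal schedule for $\hat R$. Let $R_t$ and $\hat R_t$ be the actual and predicted requests with release time at most $t$. At time $t$ the algorithm knows the nondecreasing quantities
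\[
\alpha(t)=\OPT(\hat R_t\setminus R)\qquad\text{and}\qquad\beta(t)=\OPT(R_t).
\]
It computes these optima exactly, and we make no claim about its running time.

\begin{algo}[Aggregation with predictions]\leavevmode

\noindent Start in the \emph{trusting} mode. At each time, update the mode after the releases and before the services.
\begin{enumerate}[(i)]
\item While trusting, perform the services of the predicted schedule.
\item When $\alpha(t)>\beta(t)$ in the trusting mode, serve all pending requests by one service and stop trusting. Resume trusting as soon as $\beta(t)\ge2\alpha(t)$.
\item Pass all unpredicted requests, and all requests released while not trusting, to one copy of the algorithm of Theorem~\ref{thm:main}. Perform its services too.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:pred}]
Every request not handled by~(iii) is served in time by~(i) or~(ii). We bound the three costs.

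The services in~(i) cost at most $\OPT(\hat R)\le\OPT+\eta$. For a second bound, let $t$ be the time of the last of them. The predicted services up to time $t$ cost at most $\OPT(\hat R_t)$, since otherwise replacing them by an optimal schedule for $\hat R_t$ would improve the predicted schedule. As the algorithm is trusting at time $t$, this is at most $\alpha(t)+\beta(t)\le2\OPT$.

A service in~(ii) at time $t$ costs at most $\beta(t)<\alpha(t)$. The value of $\beta$ more than doubles from one such service to the next. Together they cost at most $2\min\{\OPT,\eta\}$.

While the algorithm is not trusting, $\beta(t)<2\alpha(t)$. So the requests released in that mode have optimum at most $2\OPT(\hat R\setminus R)$. Hence~(iii) costs at most $\rho\min\{\OPT,2\eta\}$.

The total is at most $\min\{\OPT+(2\rho+3)\eta,\ (\rho+4)\OPT\}$.
\end{proof}

\section*{Concluding remarks}

The competitive ratio of multi-level aggregation grows at most like $(\log\log n)^2$. The question of a constant ratio is not resolved here, and we prove no new lower bound. The two factors of $k$ in Theorem~\ref{thm:core} have separate sources. One is the size of the toll, which keeps the loss along a route bounded. The other is the number of bands that use the same ticket. It would be interesting to know whether either is necessary. It would also be interesting to extend tickets and gates to general submodular service costs, and to prove Theorem~\ref{thm:pred} for a finer cover error.

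\appendix

\section{Termination of a service}\label{app:term}

Consider a service on a tree with $N$ nodes that starts with $m$ active requests. A gate $u$ is always tested for the earliest active deadline in $T_u$, and this deadline does not decrease during the service.

For each gate $u$ and deadline $d$, at most one deposit brings $x_u+b_u(d)$ up to $\toll_u(d)$. There is also at most one payout, because afterwards the gate stays open for $d$. So there are $O(Nm)$ such deposits and payouts. Each node is bought at most once, so there are $O(Nm)$ calls.

Every other iteration of \Spend{} exhausts the money of its call, makes a request inactive, or buys a node. The service therefore ends after $O(Nm)$ iterations.

\section{The two reductions}\label{app:red}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Partition the edges into downward paths, continuing each path into a child with the most leaves. Consider a path from the root to a leaf. Whenever it changes from one path of the partition to another, the number of leaves below it at least halves. So it uses at most $1+\lfloor\log_2n\rfloor$ of these paths.

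Let $P$ be a path of the partition with top node $x$. For $i\in\mathbb Z$, the \emph{class} $(P,i)$ consists of the nodes of $P$ whose distance from $x$ lies in $(2^{i-1},2^i]$. Every non-root node lies in exactly one class. Build a new tree on $r$ and the nonempty classes. The class $(P,i)$ gets weight $2^i$. Its parent is the class of $x$, or $r$ if $x=r$. The new tree has depth at most $1+\lfloor\log_2n\rfloor$. Move each request to the class of its node, and run the given algorithm on the new tree.

When it performs a service, we take for each class $(P,i)$ in that service the nodes of $P$ within distance $2^i$ of the top of $P$. These nodes form a service in the original tree. It serves at least the same requests and costs no more.

Conversely, a service in the original tree contains an initial segment of each path $P$. If this segment has length $\lambda>0$, the classes $(P,i)$ that it meets weigh at most $\sum_{i\le\lceil\log_2\lambda\rceil}2^i<4\lambda$ in total. Together with $r$, all the classes met form a service in the new tree. So the optimum grows by a factor of at most $4$.
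\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:delay}]
Let $w_{\min}$ be the smallest edge weight. For the $i$th request $q$, put $\varepsilon_q=w_{\min}/(2i^2)$. Then $\sum_q\varepsilon_q\le w_{\min}\le\OPT$ on every nonempty input.

Let $p_q$ be the weight of the path from $r$ to $v_q$. Let $J$ be the least integer with $2^J\varepsilon_q\ge p_q$. For $0\le j\le J$, let $t_j$ be the last time with $\delta_q(t_j)\le2^j\varepsilon_q$. It exists because $\delta_q$ is left-continuous and tends to infinity. Replace $q$ by $J+1$ copies at $v_q$. Copy $j$ has window $[a_q,t_j]$. Its penalty is $2^j\varepsilon_q$ for $j<J$, and $\infty$ for $j=J$. We run the given algorithm on the copies.

Suppose a schedule first includes $v_q$, from time $a_q$ on, at a time $t\le t_J$. Let $j$ be the least index with $t\le t_j$. The copies of $q$ then incur the total penalty $(2^j-1)\varepsilon_q$. The waiting cost of $q$ is at most $2^j\varepsilon_q$, and it exceeds $2^{j-1}\varepsilon_q$ if $j\ge1$. Thus the waiting cost is at most the penalty plus $\varepsilon_q$, and the penalty is at most twice the waiting cost.

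If the optimal schedule serves $q$ after $t_J$, its waiting cost exceeds $p_q$. In that case we add a separate service for $q$ at time $a_q$. Hence the instance with penalties has optimum at most $2\OPT$. The algorithm serves each $q$ by time $t_J$, so its true cost is at most $2\rho\cdot\OPT+\sum_q\varepsilon_q\le(2\rho+1)\OPT$.
\end{proof}

\end{document}
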